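\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[itemize]{leftmargin=*, itemsep=1ex, label=$\circ$}
\setlist[enumerate]{label=\textup{(\alph*)}, itemsep=1ex}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sO}{\mathscr O}
\newcommand{\sV}{\mathscr V}
\newcommand{\sW}{\mathscr W}
\newcommand{\frg}{\mathfrak g}
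\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\tilde{\mathrm c}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\title[Uniformization of klt pairs with real coefficients]{Uniformization of klt pairs with real coefficients by bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X, \Delta)$ be a complex-projective klt pair with arbitrary real coefficients and $K_X + \Delta$ ample. We show that $(X, \Delta)$ is a cone manifold modelled on a bounded symmetric domain if and only if it has a uniformizing system of Hodge bundles satisfying a Chern class equality. The equality is needed only for the ball factors of dimension at least two. A finite cover of such a pair is the product of a compact locally symmetric manifold and of complex hyperbolic cone manifolds. For standard coefficients, we recover a theorem of Graf and Patel.
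\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Graf and Patel~\cite[Theorem~1.2]{GP24} proved that a projective klt pair $(X, \Delta)$ with standard coefficients and $K_X + \Delta$ ample is a quotient of a bounded symmetric domain $\cD = G_0 / K_0$ exactly when it has a uniformizing system of Hodge bundles satisfying a Chern class equality. In this article we remove the assumption on the coefficients. One can then no longer expect a quotient of $\cD$. The moduli spaces of weighted points on the line studied by Deligne--Mostow~\cite{DM86} and Thurston~\cite{Thu98} show what to expect instead: they are \emph{cone manifolds} modelled on the ball, with cone angles that vary continuously.

The closest earlier results are the following.
\begin{itemize}
\item For standard coefficients, \cite{GP24} builds on work of Yau~\cite{Yau78}, Simpson~\cite{Sim88}, Greb--Kebekus--Peternell--Taji~\cite{GKPT20}, Patel~\cite{Pat23} and Claudon--Graf--Guenancia~\cite{CGG24}.
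\item If $\cD$ has no higher-dimensional ball factor, there are criteria in terms of tensors that involve no Chern classes. See Graf--Patel~\cite{GP25} for $\Delta = 0$, and Catanese--Franciosi~\cite{CF26} for standard coefficients under a hypothesis on the orbifold fundamental group.
\item For non-standard coefficients, Miyaoka--Yau inequalities were proved by Langer~\cite{Lan03}, Guenancia--Taji~\cite{GT22} and Li~\cite{Li21}.
\item For hyperplane arrangements, cone metrics of constant holomorphic sectional curvature were constructed by Couwenberg--Heckman--Looijenga~\cite{CHL05}. Panov~\cite{Pan09} and de Borbon--Panov~\cite{dBP21} obtain flat cone metrics from Mochizuki's correspondence for parabolic bundles, and we follow them in using this tool.
\end{itemize}

\begin{setup} \label{std}
Let $(X, \Delta)$ be a complex-projective klt pair of dimension $n$ with $K_X + \Delta$ ample, where $\Delta = \sum (1 - \beta_i) \Delta_i$ with real numbers $0 < \beta_i < 1$. We write $X^* = X_{\mathrm{reg}} \setminus \supp \Delta$, and $X^1 \supset X^*$ for the locus where both $X$ and $\supp \Delta$ are smooth. For $U \subset X$, we set $U^* = U \cap X^*$.
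\end{setup}

We take $G_0 = \Aut(\cD)$, give $\cD$ its K\"ahler--Einstein metric, and use the Harish-Chandra realization $\cD \subset \C^n$, in which the stabilizer $K_0$ of the origin acts unitarily.

\begin{dfn}[Cone manifolds] \label{dfn cone}
A \emph{conical $\cD$-metric} on $(X, \Delta)$ is a K\"ahler metric on $X^*$ that is locally holomorphically isometric to $\cD$ and that, near each point of $\Delta_i \cap X^1 = \{ w_1 = 0 \}$, is quasi-isometric to
\begin{equation} \label{model}
|w_1|^{2 \beta_i - 2} |dw_1|^2 + |dw_2|^2 + \dots + |dw_n|^2.
\end{equation}
It makes $(X, \Delta)$ a \emph{cone manifold modelled on $\cD$} if \emph{every} point $x \in X$ has a neighbourhood $B$ with the following property: $B^*$ has a developing map $z$ to $\cD$ with monodromy in $K_0$, and $|z|$ extends to a proper continuous function $B \to [0, \eps)$ that vanishes exactly at $x$.
\end{dfn}

This is a complex-analytic form of Thurston's notion. The dilations of $z$ make $B$ a cone with vertex $x$, and $X$ is the metric completion of $X^*$ (Lemma~\ref{cones}). For standard coefficients, it means that $(X, \Delta) \cong \cD / \Gamma$ for a cocompact lattice $\Gamma$ (Lemma~\ref{standard}).

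Let $\frg$ be the complexified Lie algebra of $G_0$, and let $\mathfrak b \subset \frg$ be the ideal corresponding to those irreducible factors of $\cD$ that are balls of dimension at least two.

\begin{thm}[Uniformization for real coefficients] \label{main}
Let $(X, \Delta)$ be as in Setup~\ref{std}, with $n \ge 2$, and let $\cD$ be any bounded symmetric domain. The following conditions are equivalent.
\begin{enumerate}
\item\label{m1} $(X, \Delta)$ is a cone manifold modelled on $\cD$.
\item\label{m2} $(X, \Delta)$ has a uniformizing system of Hodge bundles $(P, \theta)$ for $G_0$ with
\[ \cc_2(P \times_K \frg) \cdot [K_X + \Delta]^{n-2} = 0. \]
\item\label{m3} $(X, \Delta)$ has a uniformizing system of Hodge bundles $(P, \theta)$ for $G_0$ with
\[ \cc_2(P \times_K \mathfrak b) \cdot [K_X + \Delta]^{n-2} = 0. \]
\end{enumerate}
\end{thm}

Uniformizing systems are defined in Section~\ref{sec prelim} and the class $\cc_2$ in Section~\ref{sec chern}. For standard coefficients, both agree with the notions in~\cite{GP24}. Our second result says that all the new examples come from the ball.

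\begin{thm}[Product decomposition] \label{split}
Let $(X, \Delta)$ as in Setup~\ref{std} be a cone manifold modelled on $\cD$. Then there is a finite cover $f \colon X' \to X$, \'etale over $X^*$, with $K_{X'} + \Delta' = f^*(K_X + \Delta)$ and
\[ (X', \Delta') \cong (Z, 0) \times (Y_1, D_1) \times \dots \times (Y_r, D_r). \]
Here $Z$ is a projective manifold whose universal cover is a bounded symmetric domain (or a point), $r \ge 0$, and each $(Y_j, D_j)$ is a cone manifold modelled on a ball $\mathbb B^{m_j}$, $m_j \ge 1$.
\end{thm}

We do not treat coefficients equal to one, or negative coefficients.

\subsection*{Outline of proof}

The implication from~\ref{m3} to~\ref{m1} has a global and a local part.

\begin{thm}[Existence of the metric] \label{metric}
If condition~\ref{m3} of Theorem~\ref{main} holds, then $(X, \Delta)$ carries a conical $\cD$-metric.
\end{thm}

\begin{thm}[Criterion for conical singularities] \label{regular}
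In Setup~\ref{std}, every conical $\cD$-metric makes $(X, \Delta)$ a cone manifold modelled on $\cD$.
\end{thm}

Two facts on which the standard case rests are no longer true. First, the pair need not be an orbifold in codimension two: think of many plane branches through a point, all with small coefficients. We replace the orbifold tangent bundle by a canonical parabolic bundle on a resolution. Second, the local monodromy groups can be infinite, so that no finite cover removes the singularities. We show instead that they have a fixed point in $\cD$, using the positivity of the tangent sheaf of a Koll\'ar component. Theorem~\ref{split} follows from the local structure by studying closures of leaves, in the spirit of Molino~\cite{Mol88} and Frankel~\cite{Fra95}.

\subsection*{Applications}

Let $(X, \Delta)$ be as in Setup~\ref{std}, with $n \ge 2$.

\begin{cor}[The ball] \label{cor ball}
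The pair $(X, \Delta)$ is a complex hyperbolic cone manifold if and only if
\[ \big[ 2(n+1) \, \cc_2(X, \Delta) - n \, \cc_1(X, \Delta)^2 \big] \cdot [K_X + \Delta]^{n-2} = 0. \]
In this case, all analytic germs of $(X, \Delta)$ are weighted homogeneous.
\end{cor}

\begin{cor}[The polydisc] \label{cor disc}
If $\cT_{(X, \Delta)}$ is a direct sum of parabolic line bundles on $X^1$, then a cover as in Theorem~\ref{split} is the product of a smooth polydisc quotient and of curves with weighted marked points.
\end{cor}

\begin{cor}[Higher rank] \label{cor rank}
Assume that all irreducible factors of $\cD$ have rank at least two. If $(X, \Delta)$ has a uniformizing system of Hodge bundles for $G_0$, then all coefficients of $\Delta$ equal $\frac12$, and $(X, \Delta) \cong \cD / \Gamma$ for a cocompact lattice $\Gamma$.
\end{cor}

\section{Preliminaries} \label{sec prelim}

\subsection{Parabolic bundles}

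Let $D$ be a simple normal crossing divisor on a smooth variety $Y$. A \emph{parabolic bundle} is a vector bundle on $Y \setminus D$ together with local multivalued frames $(t^{a_1} e_1, \dots, t^{a_r} e_r)$ along $D$. Here the $e_k$ are meromorphic, the $t^{a_k}$ are monomials with real exponents in the local equations of $D$, and the transition matrices are locally bounded. These are the (locally abelian) filtered bundles of~\cite{Moc06}. They have tensor products, pullbacks and real Chern classes. A section is \emph{bounded} if it is locally bounded in these frames. For a meromorphic section, this means that its order along each prime divisor, a real number, is nonnegative.

The tangent bundle $\cT_{(X, \Delta)}$ is the parabolic bundle on $X^1$ with frames
\[ w_1^{1 - \beta_i} \partial_{w_1}, \ \partial_{w_2}, \ \dots, \ \partial_{w_n}, \]
which are orthonormal for~\eqref{model}. For rational coefficients, it corresponds to the adapted tangent sheaf on an adapted cover, and the Mehta--Ramanathan theorem applies to it. We use the following results.

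\begin{thm}[{Guenancia--Taji~\cite[Theorem~C and Section~4.4]{GT22}}] \label{GT}
In Setup~\ref{std}, if $\Delta$ is rational, then $\cT_{(X, \Delta)}$ is semistable with respect to $K_X + \Delta$.
\end{thm}

\begin{thm}[Mochizuki] \label{Moc}
Let $Y$ be projective and polarized.
\begin{enumerate}
\item\label{Moc1} If $\dim Y = 2$, a stable parabolic logarithmic Higgs bundle with $\mathrm c_1 = 0$ has $\mathrm c_2 \ge 0$. Equality holds if and only if it has a pluriharmonic metric adapted to the parabolic structure, which is then unique up to a scalar. The parabolic bundle of any tame harmonic bundle has $\mathrm{ch}_2 = 0$ \cite[Theorems~1.4 and~1.6]{Moc06}.
\item\label{Moc2} An irreducible local system on $Y \setminus D$ has a tame purely imaginary pluriharmonic metric, unique up to a scalar \cite[Theorem~25.28]{Moc07}.
\end{enumerate}
\end{thm}

The next lemma is a strict version of~\cite[Theorem~1.6]{Ou23}, with nearly the same proof.

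\begin{lem} \label{fano}
Let $(E, \Delta_E)$ be a projective klt pair with rational coefficients and $-(K_E + \Delta_E)$ ample. Then $\mu_{\min}(\cT_{(E, \Delta_E)}) > 0$ for every ample polarization.
\end{lem}

\begin{proof}
Let $\sF \ne 0$ be the part of the Harder--Narasimhan filtration with positive slopes, and suppose that it is a proper subsheaf. By~\cite[Theorem~1.4]{CP19}, it is the foliation defined by a rational fibration. The quotient by $\sF$ has determinant $K_\sF - K_E - \Delta_E^{\mathrm{ver}}$, where ``ver'' denotes the vertical part; see~\cite[Section~4]{Ou23}. Choose a vertical prime divisor $A$ and a boundary $\Theta \ge \Delta_E + \eps A$ with $(E, \Theta)$ klt and $K_E + \Theta \equiv 0$. By~\cite[Theorem~1.10]{Ou23}, applied on a small $\Q$-factorialization, $K_\sF - K_E - \Theta^{\mathrm{ver}}$ is pseudoeffective. So the quotient has positive degree, contrary to the choice of $\sF$.
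\end{proof}

\subsection{Uniformizing systems of Hodge bundles}

Write the Hodge decomposition as $\frg = \frg^{-1} \oplus \frg^0 \oplus \frg^1$. Set $V = \frg^{-1}$, and identify $\frg^1$ with $V^*$ by the Killing form. The complexification $K$ of $K_0$ is the group of graded automorphisms of $\frg$. Equivalently, it is the stabilizer in $\mathrm{GL}(V)$ of the tensor
\[ \sigma_0 \in (V^*)^{\otimes 2} \otimes V^{\otimes 2}, \qquad \sigma_0(v, \xi, w) = [[v, \xi], w]. \]
The group $K$ is reductive and contains its centralizer, so the orbit of $\sigma_0$ is closed by Luna's criterion~\cite{Lun75}.

\begin{dfn} \label{dfn system}
A \emph{uniformizing system of Hodge bundles} on $(X, \Delta)$ is a holomorphic principal $K$-bundle $P$ on $X^*$ with an isomorphism $\theta \colon \cT_{X^*} \to P \times_K V$, such that the tensor field $\sigma$ induced by $\sigma_0$ is a bounded tensor of $\cT_{(X, \Delta)}$ on $X^1$.
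\end{dfn}

Since the orbit is closed, this says that $P$ contains frames that are locally uniformly comparable to those of $\cT_{(X, \Delta)}$. Hence all other tensors defined by $P$ are bounded as well, for instance the projection from $\mathscr E nd(\cT)$ onto $P \times_K \frg^0$. Bounded tensors are algebraic, by reflexivity and GAGA. If the coefficients are standard, $\sigma$ extends to the orbifold charts with values in the same orbit. So we recover the uniformizing orbi-systems of~\cite{GP24}.

\subsection{Equivariant maps near a divisor} \label{codim one}

Let $p$ be a multivalued holomorphic map to $\cD$ on the complement of $\{ w_1 \cdots w_m = 0 \}$ in a polydisc, with monodromy in $K_0$. Diagonalizing the monodromy and applying Riemann's extension theorem, we get
\begin{equation} \label{monomial}
p = (z_1, \dots, z_n), \qquad z_k = w^{a_k} h_k, \qquad a_k \in [0, 1)^m, \quad h_k \text{ holomorphic}.
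\end{equation}
The limit values lie in $\cD$, by the maximum principle for the norm whose unit ball is $\cD$. So $p^* \cT_\cD$ is a parabolic bundle with frame $(\partial_{z_k})$, and in this frame the metric of $\cD$ is bounded above and below.

Suppose that $m = 1$ and that the exponents are $(\beta, 0, \dots, 0)$. Then $dp$ is bounded with respect to~\eqref{model}, and
\[ dz_1 \wedge \dots \wedge dz_n = w_1^{\beta - 1} \, j \; dw_1 \wedge \dots \wedge dw_n \]
for a holomorphic function $j$, the \emph{reduced Jacobian}. Near a point of the divisor where $j \ne 0$, there are coordinates in which
\begin{equation} \label{normal form}
p = (w_1^\beta, w_2, \dots, w_n).
\end{equation}

The developing map of a conical $\cD$-metric has this form. Indeed, radial segments have finite length and small meridians are short, so the monodromy has a fixed point, and $dp$ is an isomorphism of parabolic bundles. Since the zero set of $j$ is a divisor, a conical $\cD$-metric that is given only outside a subset of codimension two extends to one in the sense of Definition~\ref{dfn cone}.

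\section{Chern classes of klt pairs} \label{sec chern}

In this section, $X^\circ \subset X$ is a sufficiently small open set containing $X^1$ whose complement has codimension at least three. We consider log resolutions $\pi \colon Y \to X^\circ$ that are isomorphisms over $X^1$, with boundary $D = Y \setminus X^*$. Over each component of $X^\circ \setminus X^1$, we may assume that all strata of $D$ are smooth, so that $\pi$ is a family of resolutions of surfaces.

A parabolic bundle on a surface can be restricted to a compact boundary curve $C$, by grouping the frame vectors according to their exponent along $C$ modulo $\mathbb Z$ and taking leading terms. The result is a sum of parabolic bundles on $C$, each formally twisted by a real multiple of the normal bundle. Degree and semistability have their usual meaning, and tensor products of semistable bundles are semistable.

\begin{dfn}
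A parabolic bundle on $(Y, D)$ is \emph{balanced} if its restriction to every $\pi$-contracted curve is semistable of degree zero.
\end{dfn}

This property is preserved by tensor operations, direct summands and pullback to higher models.

\begin{lem} \label{max}
A meromorphic section of a balanced bundle $\sV$ that is bounded over $X^1$ is bounded on $Y$. In particular, a parabolic bundle on $X^1$ has at most one balanced extension, up to pullback to higher models.
\end{lem}

\begin{proof}
We may cut down to a general surface. Let $m_j$ be the order of the section along the exceptional curve $C_j$, and set $M = \sum m_j C_j$. The leading term along $C_j$ is a nonzero bounded section of $\sV(-M)|_{C_j}$. Hence $M \cdot C_j \le 0$ for all $j$, and $M \ge 0$ by the negativity lemma. For the last assertion, apply this to the identity map in both directions.
\end{proof}

\begin{prp} \label{balanced}
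On a suitable log resolution, $\cT_{(X, \Delta)}$ has a balanced extension $\cT^\flat$. Its determinant is $-\pi^*(K_X + \Delta)$, and the map $\cT_Y(-\log D) \to \cT^\flat$ is bounded.
\end{prp}

The weights in the proof are chosen by minimizing a normalized volume. The relation between such volumes and local Euler numbers is studied in~\cite{Li21}.

\begin{proof}
We work \'etale locally at the generic point of a codimension two component $Z$ of $X \setminus X^1$. There $X$ has quotient singularities~\cite[Proposition~9.3]{GKKP11}. By Lemma~\ref{max}, balanced extensions constructed over smooth quasi-\'etale charts are invariant under the local groups and agree on overlaps. They descend to a sufficiently high log resolution, because finite covers are monomial near normal crossings. So we may assume that $X$ is smooth, with coordinates $x, y, u_1, \dots, u_{n-2}$ and $Z = \{ x = y = 0 \}$.

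\smallskip\noindent\emph{Step I: the weights.}
For $\lambda \in \R_{>0}^2$, let $v_\lambda$ be the monomial valuation in $x, y$ with weights $\lambda$. Its log discrepancy $A(\lambda) = \lambda_1 + \lambda_2 - v_\lambda(\Delta)$ is convex and piecewise linear in $\lambda$. As the pair is klt,
\begin{equation} \label{izumi}
A(\lambda) \ge \eps (\lambda_1 + \lambda_2)
\end{equation}
with $\eps > 0$ independent of the coordinates. Choose $\lambda$ minimizing $A(\lambda) / \sqrt{\lambda_1 \lambda_2}$, and put $A = A(\lambda)$. The initial divisor of $\Delta$ has the form
\[ a \{ x = 0 \} + b \{ y = 0 \} + \sum_j c_j \{ y^k = t_j(u) \, x^l \}. \]
If the last sum is nonempty, we scale $\lambda$ to be the pair $(k, l)$ of coprime integers. The right derivatives of $A(\lambda)$ in the two variables are $1 - a$ and $1 - b$, so minimality gives the first two of the inequalities
\begin{equation} \label{Kss}
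(1 - a) \lambda_1 \ge A/2, \qquad (1 - b) \lambda_2 \ge A/2, \qquad (1 - c_j) kl \ge A/2.
\end{equation}
If $k, l \ge 2$, the third one follows from $A \le k + l - c_j kl \le (1 - c_j) kl$. Suppose that it fails, with $k = 1$, say. Replace $y$ by $y - t_j x^l$. Then the second inequality fails at $\lambda$. The function being minimized is quasi-convex, so its new minimum is smaller and is attained where $\lambda_2 / \lambda_1 > l$. By~\eqref{izumi} these ratios remain bounded. As $l$ increases at each step, \eqref{Kss} holds after finitely many coordinate changes.

\smallskip\noindent\emph{Step II: the frames.}
We define a toric modification $Y_0 \to X$ and local multivalued functions $\varphi$ along its exceptional divisors.
\begin{itemize}
\item \emph{Case 1: some $c_j$ occurs.} Let $Y_0$ be the weighted blow-up with weights $(k, l)$ and exceptional divisor $E$. Set $\varphi = s^{A/2}$, where $s$ is any local equation of $E$ in an orbifold chart.
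\item \emph{Case 2: no $c_j$ occurs.} Then $A(\cdot)$ is linear near $\lambda$, and $(1 - a) \lambda_1 = (1 - b) \lambda_2$. Let $Y_0$ extract two divisors $E^+$ and $E^-$, whose rational slopes are slightly larger and slightly smaller than $\lambda_2 / \lambda_1$. Set $\varphi = x^{1-a}$ along $E^+ \setminus E^-$ and $\varphi = y^{1-b}$ along $E^- \setminus E^+$.
\end{itemize}
Let $Y \to Y_0$ be a log resolution, toric near $E^+ \cap E^-$. Let $\gamma$ be the local monomial whose order along each component of $D$ is its log discrepancy for $(X, \Delta)$. Along the exceptional divisors of $Y_0$, the order of $\gamma / \varphi^2$ is nonnegative. Since $a, b, c_j < 1$, inversion of adjunction shows that each of these divisors, together with the strict transform of $\Delta$, forms a log canonical pair on $Y_0$. Hence $\gamma / \varphi^2$ is bounded on $Y$, over the domain of $\varphi$.

The form $d\varphi / \varphi$ has nonzero residues along the exceptional locus. So we can complete $du_1, \dots, du_{n-2}, d\varphi / \varphi$ by a form $\eta$ to a local frame of $\Omega^1_Y(\log D)$. We define the dual $\Omega^\flat$ of $\cT^\flat$ by the frames
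\begin{equation} \label{frames}
du_1, \ \dots, \ du_{n-2}, \quad d\varphi, \quad \gamma \varphi^{-1} \eta.
\end{equation}
The choice of $\eta$ is irrelevant because $\gamma / \varphi^2$ is bounded. In Case~1, we use a single chart at each point where the strict transform of $\Delta$ meets $E$. Elsewhere $|\gamma| \asymp |\varphi|^2$, so the choice of $s$ is irrelevant too. In Case~2, both definitions agree near $E^+ \cap E^-$ with the frame $du_\bullet, d(x^{1-a}), d(y^{1-b})$, which we use there. Over $X^1$, the frames~\eqref{frames} define the dual of $\cT_{(X, \Delta)}$. They consist of bounded logarithmic forms, and their determinant is $\gamma$ times a logarithmic volume form. This gives the last two assertions.

\smallskip\noindent\emph{Step III: semistability.}
On a contracted curve other than those coming from $E$ in Case~1, the forms $du_\bullet$ and $d\varphi$ give a filtration of $\Omega^\flat$ with line bundle quotients of degree zero. It remains to consider a fibre $\mathbb P^1$ of $E \to Z$. The different $\sum \delta_i q_i$ on it has $1 - \delta_i$ equal to $(1 - a)/l$, $(1 - b)/k$ or $1 - c_j$. Thus $e := 2 - \sum \delta_i = A / kl$, and~\eqref{Kss} says that $1 - \delta_i \ge e/2$.

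Modulo the $du_\bullet$ and up to a twist, $\Omega^\flat|_{\mathbb P^1}$ is the extension of $\sO$ by $K_{\mathbb P^1} + \sum \delta_i q_i$ induced by the Euler sequence. Its degree is $-e$. A line subbundle other than $K_{\mathbb P^1} + \sum \delta_i q_i$ is spanned by a homogeneous one-form on $\C^2$ of some weight $d \ge 1$, with coprime coefficients, whose contraction with the Euler field is a nonzero polynomial of degree $d$. Its parabolic degree is $-d$ plus the sum of the $\delta_i$ over those $q_i$ that are roots of this polynomial. This is at most $-d e / 2 \le -e/2$. So the extension is semistable, and $\Omega^\flat$ is balanced.
\end{proof}

\begin{dfn}
If a parabolic bundle $\sV$ on $X^1$ has a balanced extension $\sV^\flat$, we set
\[ \cc_2(\sV) = \pi_* \mathrm c_2(\sV^\flat) \in A_{n-2}(X^\circ)_\R = A_{n-2}(X)_\R. \]
We write $\cc_2(X, \Delta) = \cc_2(\cT_{(X, \Delta)})$ and $\cc_1(X, \Delta) = -[K_X + \Delta]$.
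\end{dfn}

The pullback of an orbifold bundle, or of a parabolic bundle on a normal crossing pair, is balanced. In these cases $\cc_2$ is therefore the usual class.

Now let $(P, \theta)$ be a uniformizing system. The bundle $\sE = P \times_K \frg$ is the image of a bounded idempotent of $\cT \oplus \mathscr E nd(\cT) \oplus \cT^*$. By Lemma~\ref{max} and Proposition~\ref{balanced}, it has a balanced extension $\sE^\flat$, on which the grading, the bracket and the Killing form are bounded. So $\cc_2(\sE)$ is defined, and $\ad \circ \, \theta$ makes $\sE^\flat$ a self-dual parabolic logarithmic Higgs bundle. The same holds for each summand in
\[ \sE = \bigoplus\nolimits_J \sE_J, \]
where $J$ runs through the orbits of $\pi_1(X^*)$ on the simple ideals of a fibre. We write $\cT_J = \sE_J^{-1}$, and $\theta_J$, $\cD_J$ for the corresponding factors of $\theta$ and $\cD$. The bundle $P \times_K \mathfrak b$ is the sum of some of the $\sE_J$.

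\section{Proof of Theorem~\ref{metric}} \label{sec metric}

Set $H = K_X + \Delta$. For each $J$ we construct an equivariant map $p_J$ from the universal cover of $X^*$ to $\cD_J$. We then show that their product is a developing map.

\subsection*{Step I: stability on a surface}

Let $H_1, \dots, H_{n-1}$ be rational ample classes close to $H$, and let $m$ be large and divisible. Let $S \supset C$ be general complete intersections of $mH_1, \dots, mH_{n-2}$ and of $mH_1, \dots, mH_{n-1}$. Then $S \subset X^\circ$ and $C \subset X^1$. We compute all slopes on $C$, and we denote the slope of $\cT_{(X, \Delta)}$ by $-\mu < 0$.

Given $\eps > 0$, we may assume that all Harder--Narasimhan slopes of $\cT_{(X, \Delta)}|_C$ lie within $\eps \mu$ of $-\mu$. To see this, apply Theorem~\ref{GT} and the Mehta--Ramanathan theorem to a nearby rational klt boundary with the same support, and use that the extreme slopes depend continuously on the weights and on the polarization. It follows that
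\begin{equation} \label{slopes}
\mu_{\max}(\sE_J^k) \le (k + 2 \eps) \mu \qquad (k = -1, 0, 1).
\end{equation}

We claim that the Higgs bundle $\sE_J|_S$ is stable. It suffices to test graded subsheaves. Let $\sF$ be a nonzero proper saturated graded subsheaf of degree $\ge 0$ that is invariant under $\theta(\cT_S)$. By~\eqref{slopes}, all slopes of $\sF$ and of $\sE_J / \sF$ are $O(m^{n-1})$. Those of the normal bundle $N_S$ are positive and of order $m^n$. So the map $N_S \otimes \sF \to \sE_J / \sF$ induced by $\theta$ vanishes. A general fibre $W \subset \frg$ of $\sF$ therefore satisfies $[V, W] \subset W$.

Let $(e_a)$ be an orthonormal basis of $V$. Then $\sum [\ad e_a, (\ad e_a)^*]$ acts on $\frg^k$ as $-ck$, for some $c > 0$. Taking the trace against the orthogonal projection $\Pi$ onto $W$ gives
\[ c \, (\dim W^{-1} - \dim W^1) = \sum\nolimits_a \big| [\Pi, \ad e_a] \big|^2. \]
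The right-hand side vanishes only if $W$ is an ideal, which is excluded because $J$ is a single orbit. So $\dim W^1 < \dim W^{-1}$, and~\eqref{slopes} gives $\deg \sF < 0$ if $\eps$ is small. This proves the claim.

Stability is an open condition, so $\sE_J^\flat$ is stable on $\pi^{-1}(S)$ for some ample class. By Theorem~\ref{Moc}\ref{Moc1},
\begin{equation} \label{BG}
\cc_2(\sE_J) \cdot H_1 \cdots H_{n-2} \ge 0 \qquad \text{for all $H_i$ near $H$.}
\end{equation}
A multilinear form with this property that vanishes at $(H, \dots, H)$ is zero, as one sees by varying one argument at a time. Thus, if $\sE_J \subset P \times_K \mathfrak b$, our assumption gives $\cc_2(\sE_J) \cdot S = 0$.

\subsection*{Step II: factors with vanishing Chern class}

Assume that $\cc_2(\sE_J) \cdot S = 0$. By Theorem~\ref{Moc}\ref{Moc1}, $\sE_J|_{S^*}$ has an adapted pluriharmonic metric, and the associated local system $\mathbb V$ is irreducible. As in~\cite[Section~8]{Sim88}, the grading is orthogonal and the bracket is flat. In particular, the adjoint of the Higgs field acts by derivations, so the metric defines a reduction to $K_0$. We obtain a variation of Hodge structure on $S^*$, with a period map to $\cD_J$ whose differential is $\theta_J|_{\cT_S}$.

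By the Lefschetz theorem~\cite[Part~II, \S1.2]{GM88}, $\pi_1(S^*) = \pi_1(X^*)$. So $\mathbb V$ extends to $X^*$. Let $(\sE', \theta')$ be the harmonic bundle given by Theorem~\ref{Moc}\ref{Moc2}. By uniqueness, it restricts to the one we have on $S^*$. The coefficients of the characteristic polynomial of $\theta'$ lie in a finite-dimensional space of logarithmic symmetric differentials that does not depend on $S$. For $m$ large, pullback to $S$ is injective on this space, so $\theta'$ is nilpotent.

Hence $(\sE', t \theta')$ is tame and purely imaginary for all $|t| = 1$. Its local system is isomorphic to $\mathbb V$ on $S^*$, and so on $X^*$. By uniqueness again, $(\sE', t \theta') \cong (\sE', \theta')$, which means that $\mathbb V$ underlies a variation of Hodge structure on $X^*$. As $\mathbb V|_{S^*}$ is irreducible, a shift of this variation extends the given one. The bracket and the real structure are flat and compatible with the Hodge decomposition over $S^*$, hence everywhere by the theorem of the fixed part. This gives the period map $p_J$ on $X^*$.

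\subsection*{Step III: the remaining factors}

Now let $J$ consist of discs or of domains of rank at least two. This step is not needed under condition~\ref{m2}.

Let $\omega$ be the K\"ahler--Einstein current of $(X, \Delta)$, which has bounded potentials. Take a log resolution of $X$ that is an isomorphism over $X^1$, with a K\"ahler form $\omega_0$ and a section $s$ cutting out the exceptional divisor. By Guenancia--P\u aun~\cite[Section~6]{GP16}, $\omega$ is locally quasi-isometric to~\eqref{model} on $X^1$. Their Laplacian estimate and the Monge--Amp\`ere equation bound the distortion by a negative power of $|s|$. Therefore
\[ f := \log(1 + |\sigma|^2_\omega) \le c \, u, \qquad \text{where } u := -\log |s|^2 \ge 1. \]
Since $\omega$ is Einstein and $\sigma$ has two upper and two lower indices, Bochner's formula reads $\Delta_\omega |\sigma|^2 = |\nabla \sigma|^2$. In particular, $f$ is subharmonic.

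Off the exceptional divisor, $dd^c u$ is the restriction of a smooth form. Also $\int dd^c u \wedge \omega^{n-1} = 0$, because the divisor is exceptional. Integration by parts gives
\[ \int_{k < u < 2k} du \wedge d^c u \wedge \omega^{n-1} \le c \, k \int_{u > k} \omega_0 \wedge \omega^{n-1}. \]
This tends to zero as $k \to \infty$, since $u$ is integrable against $\omega_0 \wedge \omega^{n-1}$ by the Chern--Levine--Nirenberg inequality. Let $\chi_k = \chi(u/k)$ be a cut-off that equals $1$ for $u \le k$ and $0$ for $u \ge 2k$. On its support, $f$ is bounded and $\Delta$ has capacity zero. Hence
\[ \int \chi_k^2 |\nabla f|^2 \omega^n \le 4 \int f^2 |\nabla \chi_k|^2 \omega^n \longrightarrow 0. \]
So $f$ is constant and $\sigma$ is parallel.

As $\omega$ has no flat factor, it is locally a product according to the simple ideals $\frg_j \subset \frg$. A one-dimensional factor is locally isometric to the disc. For a factor of rank at least two, we argue as in~\cite{KO81}. By the Bianchi identity, its curvature takes values in the first prolongation of $\frg_j^0$, which is $\frg_j^1$ by~\cite{Och70}. It is therefore determined by the Ricci tensor, and it equals the curvature tensor of the corresponding domain. Projection to the factors in $J$ now gives $p_J$, with $dp_J = \theta_J$.

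\subsection*{Step IV: the developing map}

Let $p = (p_J)_J$. In both Steps~II and~III, we have $p_J^* \cT_{\cD_J} \cong \cT_J$ as parabolic bundles on $S \cap X^1$. The Higgs field has zero graded residue along $\Delta_i \cap S$, since $w_1 \partial_{w_1}$ has order $\beta_i > 0$. By~\cite[p.~720]{Sim90}, the monodromy around $\Delta_i$ is semisimple with eigenvalues of modulus one. So it fixes a point of $\cD$, and Section~\ref{codim one} applies. The exponents can be read off on $S$, where they are $(\beta_i, 0, \dots, 0)$.

Along $S$, the difference $dp - \theta$ vanishes on $\cT_S$. It thus induces a bounded map $N_S \to \cT_{(X, \Delta)}|_S$, which is zero because the source has positive slopes and the target has negative slopes. So the reduced Jacobian of $p$ has no zero on $S \cap X^1$. Its zero divisor extends to $X$ by the Remmert--Stein theorem, and every prime divisor of $X$ meets $S \cap X^1$. Hence there are no zeros at all, and $p$ pulls back the metric of $\cD$ to a conical $\cD$-metric. \qed

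\section{Proof of Theorem~\ref{regular} and of the main result}

The central point is the following local statement, in which $p$ need not be \'etale.

\begin{prp}[Fixed points of the local monodromy] \label{fixed}
Let $(X, \Delta)$ be a quasi-projective klt pair. Let $p$ be an equivariant holomorphic map from the universal cover of $X^*$ to $\cD$, such that $dp$ is bounded on $\cT_{(X, \Delta)}$ over $X^1$. Then every $x \in X$ has a neighbourhood $U$ such that, for a suitable choice of origin, the restriction $z$ of $p$ to $U^*$ has monodromy in $K_0$, and $|z|$ extends to a continuous function on $U$ that vanishes at $x$.
\end{prp}

\begin{proof}
We may assume that $n = \dim X \ge 2$. Enlarging $\Delta$ weakens the hypothesis, so we may also assume that $\Delta$ is rational. For a tangent vector $v$ of $X^*$, put $\|v\| = |dp(v)|$. Since $\cD$ has nonpositive bisectional curvature, $\log \| \cdot \|$ is plurisubharmonic (psh) on the tangent bundle.

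\smallskip\noindent\emph{Step I: a Koll\'ar component.}
By~\cite[Lemma~1]{Xu14}, there is a projective birational map $Y \to X$, an isomorphism away from $x$, whose fibre over $x$ is a prime divisor $E$ with $-E$ relatively ample and $(Y, \Delta_Y + E)$ plt. Here $\Delta_Y$ is the strict transform. With the different $\Delta_E$, the pair $(E, \Delta_E)$ is klt and log Fano. Outside a subset of codimension two in $E$, the pair $(Y, E)$ is a cyclic quotient of a smooth pair. We work in these charts, and we write $s$ for a local equation of $E$.

Let $\Sigma \subset Y$ be a surface cut out near $E$ by $n - 2$ general members of $|{-mE}|$, with $m$ large and divisible. Set $C = \Sigma \cap E$. Call a point of $C$ \emph{special} if it lies on $\Delta_Y$ or has nontrivial isotropy. At such a point we choose coordinates $(s, y, u)$ with $\Sigma = \{ u = 0 \}$ and $\Delta_Y \cap E \subset \{ y = 0 \}$. If $\Delta_Y = \sum b_i \{ f_i = 0 \}$ and $g = \prod |f_i|^{b_i}$, then $g|_E \asymp |y|^b$ with $b < 1$.

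Give $\cT_Y(-\log E)|_C$ the parabolic structure with frames $s \partial_s, y^b \partial_y, \partial_u$, and call the result $\sW$. There is an exact sequence
\[ 0 \longrightarrow \sO_C \longrightarrow \sW \longrightarrow \cT_{(E, \Delta_E)}|_C \longrightarrow 0. \]
On a suitable finite cover $C' \to C$, it becomes a sequence of vector bundles. It does not split, since its class maps to a nonzero multiple of $E \cdot C$ in $H^1(C', \Omega^1_{C'})$. The quotient has $\mu_{\min} > 0$, by Lemma~\ref{fano} and the Mehta--Ramanathan theorem. A quotient bundle of $\sW$ of degree $\le 0$ would thus be isomorphic to the subbundle $\sO$ and would split the sequence. Hence
\begin{equation} \label{ample}
\mu_{\min}(\sW) > 0.
\end{equation}

\smallskip\noindent\emph{Step II: estimates at the special points.}
Let $\Sigma_0$ be the complement in $\Sigma$ of the sets $\{ |y| < 1 \}$ around the special points. Extend the functions $|s|$ from these charts to the norm of the canonical section of $\sO(E)$. Let $M(r)$ be the supremum of $\|v\|$ over the unit vectors of $\cT_Y(-\log E)$ at points of $\Sigma_0$ with $0 < |s| \le r$. It is finite by the Schwarz lemma. In a special chart, for $u = 0$ and $|y| \le 1$, we claim that
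\begin{align}
g \, \| \partial_y \| & \le c \, M(|s|), \label{est1} \\
\| s \partial_s \| + \| \partial_u \| & \le c \, M(|s| / |y|^k) \qquad \text{if } |s| \le \eps |y|^k, \label{est2}
\end{align}
for suitable constants $c$, $k$, $\eps$.

On a disc $\{ s = \text{const} \}$, the function $\log (g \| \partial_y \|)$ is subharmonic away from $\Delta_Y$. By hypothesis it is bounded above, so the maximum principle gives~\eqref{est1}. Next choose $k$ and $\eps$ such that $\{ 0 < |s| < 2 \eps |y|^k \}$ does not meet $\Delta_Y$. In the coordinates $(s / y^k, y, u)$, this set is the product of two punctured discs and a polydisc. By the Schwarz lemma, $\| s \partial_s \|$ and $\| \partial_u \|$ are bounded on each punctured disc $\{ s / y^k = \text{const}, \, u = 0 \}$. The maximum principle on these discs gives~\eqref{est2}.

\smallskip\noindent\emph{Step III: decay.}
We claim that there is $0 < \delta < 1$ with $M(\delta r) \le \frac12 M(r)$ for all $r \le \delta$. Otherwise there are $r_\nu \le \delta_\nu \to 0$ with $M(\delta_\nu r_\nu) > \frac12 M(r_\nu)$. In each chart along $C$, substitute $s = \delta_\nu r_\nu s'$, and consider the psh functions
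\[ \psi_\nu(v) = \log \|v\| - \log M(r_\nu) \]
on $\cT_Y(-\log E)|_\Sigma$. Away from the special points, they extend across $s' = 0$. The rescaled transition maps converge to those of the pullback of $\sW$ to the normal bundle of $C$ in $\Sigma$.

By~\eqref{est1} and~\eqref{est2}, on each compact set away from the special points we eventually have $\psi_\nu(v) \le \log |v|_\sW + c$, with $c$ independent of the compact set. By the choice of $r_\nu$, the $\psi_\nu$ do not tend to $-\infty$ locally uniformly. So a subsequence converges in $L^1_{\mathrm{loc}}$ to a psh function $\psi \not\equiv -\infty$ with
\[ \psi(tv) = \psi(v) + \log |t|, \qquad \psi(v) \le \log |v|_\sW + c. \]
By Liouville's theorem, $\psi$ does not depend on $s'$. By the upper bound, it extends across the special points to the total space of $\sW|_{C'}$. It thus defines a semipositive singular metric on the dual of the tautological subbundle over the space of lines in $\sW|_{C'}$. Such a metric exists only if $\mu_{\max}(\sW^*) \ge 0$, see~\cite[Chapter~IV, \S3]{Nak04}. This contradicts~\eqref{ample}. The claim follows, and so
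\[ M(r) \le c \, r^\alpha \qquad \text{for some } \alpha > 0. \]

\smallskip\noindent\emph{Step IV: the fixed point.}
Let the base point tend to $C$ along a radial segment in $\Sigma_0$. Its image under $p$ has finite length and converges to a point $o \in \cD$. A homotopy class whose representatives at the moving base point have lengths tending to zero must fix $o$.

The local fundamental group of $\Sigma \cap X^*$ at $x$ is generated by loops of two kinds. The first are loops in $\Sigma_0 \cap \{ |s| = r \}$, and they have length $O(r^\alpha)$. The second are meridians of $\Delta_Y$ in the discs $\{ s = r, |y| \le 1 \}$, joined by straight segments to a general boundary point. The punctures are given by Puiseux series in $r$, so these segments are disjoint and the homotopy classes are constant for small $r > 0$. Since $b < 1$, H\"older's inequality bounds the integrals of $1/g$ over the segments uniformly. By~\eqref{est1}, these loops have length $O(r^\alpha)$ as well. So the whole group fixes $o$.

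The hypersurfaces defining $\Sigma$ are, away from $x$, transverse to a Whitney stratification of $(X, \supp \Delta)$. By the local Lefschetz theorem~\cite[Part~II, \S1.3]{GM88}, the local fundamental group of $\Sigma \cap X^*$ surjects onto $\pi_1(U^*)$, for a small conical neighbourhood $U$ of $x$. Taking $o$ as the origin, the monodromy on $U^*$ lies in $K_0$.

By~\eqref{monomial}, $|z|^2$ extends to a continuous psh function on a log resolution of $U$. It is constant on the fibres, which are compact and connected, so it descends to $U$. Its value at $x$ is the limit along our radial segment, which is zero.
\end{proof}

\subsection*{Proof of Theorem~\ref{regular}}

Apply Proposition~\ref{fixed} to the developing map of the conical metric $\omega$. By~\eqref{monomial} and the proper mapping theorem, $\{ |z| = 0 \} \subset U$ is analytic. It suffices to show that $x$ is an isolated point of this set, for then we can take $B$ to be the component of $\{ |z| < \eps \}$ containing $x$. This is where ampleness enters.

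Write the volume form of $\cD$ as $e^\Phi |dz|^2$. Then $\Phi$ is a $K_0$-invariant potential of the metric. The form $\omega^n$ defines a Hermitian metric on $K_X + \Delta$ over $X^*$, with local weight $\Phi(z) + h$ on $U^*$, where $h$ is pluriharmonic. By~\eqref{normal form}, $h$ is locally bounded on $U \cap X^1$. By normality, both $h$ and $-h$ extend as psh functions to $U$. So on a log resolution $Y \to X$, the pullback of $K_X + \Delta$ has continuous psh weights, equal to $\Phi(z)$ up to pluriharmonic terms.

Suppose that $|z|$ vanishes on an irreducible curve germ $\Lambda$ at $x$. Let $W \subset X$ be its Zariski closure, of dimension $d \ge 1$. Choose a smooth projective variety $W'$ with a map to $Y$ that is generically finite onto $W$. Outside a divisor $D' \subset W'$, the functions~\eqref{monomial} pull back to locally holomorphic functions. There the curvature form $\omega'$ is the pullback of the metric of $\cD$. Its degeneracy locus is defined by the forms $dz_{k_1} \wedge \dots \wedge dz_{k_d}$. Near $D'$, each of them is a meromorphic form times a product of real powers of holomorphic functions that vanish only on $D'$. So the closure of the degeneracy locus is analytic, hence algebraic.

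As $\Lambda$ is Zariski dense in $W$, an open piece of it lifts to $W' \setminus D'$. This lift lies in the degeneracy locus, because $z$ vanishes on it. The locus therefore dominates $W$, so $(\omega')^d = 0$ on $W' \setminus D'$. The weights are continuous, so $D'$ carries no mass. We get $[K_X + \Delta]^d \cdot W = 0$, contradicting ampleness. \qed

\subsection*{Proof of Theorem~\ref{main}}

By~\eqref{BG}, condition~\ref{m2} implies~\ref{m3}. By Theorems~\ref{metric} and~\ref{regular}, \ref{m3} implies~\ref{m1}.

Assume~\ref{m1}. The developing map pulls back the canonical variation of Hodge structure on $\cD$ to one on $X^*$. Its system of Hodge bundles is uniformizing, by~\eqref{normal form}. On a log resolution, the parabolic extension of $\sE = P \times_K \frg$ defined by the Hodge metric is the one induced by the frames $(\partial_{z_k})$ of~\eqref{monomial}. Over each neighbourhood $B$ as in Definition~\ref{dfn cone}, these frames define a flat unitary structure. So the extension is balanced, and it computes $\cc_2(\sE)$. It is self-dual, and by Theorem~\ref{Moc}\ref{Moc1} its second Chern class vanishes on general complete intersection surfaces. This gives~\ref{m2}. \qed

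\subsection*{The local structure}

We record what Definition~\ref{dfn cone} implies.

\begin{lem} \label{cones}
Let $(X, \Delta)$ be a cone manifold modelled on $\cD$. The field $\xi = \sum z_k \partial_{z_k}$ extends holomorphically to $B$, and its backward flow contracts $B$ to $x$. The germ of $(X, \Delta)$ at $x$ is weighted homogeneous. The metric completion of $X^*$ is homeomorphic to $X$.
\end{lem}

\begin{proof}
The field $\xi$ is single-valued on $B^*$. By~\eqref{normal form} and normality, it extends to $B$ and is tangent to $\Delta$. Its flow $\phi_t$ multiplies $|z|$ by $|e^t|$. As $|z|$ is proper, $\phi_t$ is defined for $\operatorname{Re} t \le 0$ and contracts $B$ to $x$. By Cartan's theorem, the $\phi_t$ with $t \in i\R$ generate a dense subgroup of a compact torus, which acts linearly in a local embedding. The weights of $\xi$ are positive, so the germ is weighted homogeneous.

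The flow line from $y \in B^*$ towards $x$ has length at most $c |z(y)|$. Any two such lines have the same endpoint $\hat x$ in the completion, since the flow shrinks a path joining them. Conversely, $|z|$ is Lipschitz and proper. So a sequence in $X^*$ converges to $\hat x$ if and only if it converges to $x$. As $X$ is compact, the last assertion follows.
\end{proof}

\begin{lem} \label{standard}
A cone manifold $(X, \Delta)$ modelled on $\cD$ with standard coefficients is the quotient of $\cD$ by a cocompact lattice.
\end{lem}

\begin{proof}
The monodromy on $B^*$ factors through the regional orbifold fundamental group, which is finite~\cite{Bra21}. On the corresponding finite cover of $B$, the map $z$ is a finite map to a ball. It is \'etale in codimension one by~\eqref{normal form}, hence an isomorphism by purity. So $(X, \Delta)$ is a compact orbifold locally isometric to $\cD$, and~\cite[Theorem~1.4]{GP24} applies.
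\end{proof}

\section{Proof of Theorem~\ref{split} and of the corollaries}

We use the following lemma both locally and globally.

\begin{lem} \label{goursat}
Let $q = (q_1, q_2) \colon W \to W_1 \times W_2$ be a finite surjective morphism of normal varieties, where $q_1$ and $q_2$ have irreducible general fibres. Assume that, outside a subset of codimension two, $W$ is analytically locally a product on which $q_k$ depends only on the $k$-th factor. Then $W = (\hat W_1 \times \hat W_2) / F$, where the finite group $F$ acts diagonally, faithfully on each factor, and $W_k = \hat W_k / F$. This presentation is determined by $q$.
\end{lem}

\begin{proof}
The Jacobian of $q$ is locally a product, so each component of the branch divisor is pulled back from a factor. By purity, $q$ is \'etale over a product of smooth Zariski open sets. It corresponds to a subgroup $\Lambda \subset \Pi_1 \times \Pi_2$ of finite index in the fundamental group, which surjects onto both factors. By Goursat's lemma, $(\Lambda \cap \Pi_1) \times (\Lambda \cap \Pi_2)$ is normal in $\Lambda$, with quotient $F \cong \Pi_k / (\Lambda \cap \Pi_k)$. This subgroup defines the required cover, and it is the only one that does.
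\end{proof}

\subsection*{Step I: reflections}

By~\eqref{normal form}, the monodromy $r_i$ around $\Delta_i$ is a complex reflection with eigenvalue $\zeta = e^{2 \pi \sqrt{-1} \beta_i}$. If it permutes the irreducible factors of $\cD$ nontrivially, then it exchanges two discs, since it fixes a hyperplane. In that case $\beta_i = \frac12$. The finite cover on which the monodromy preserves every factor is thus branched only along such components, to order two. With the crepant boundary, it is again a pair as in Setup~\ref{std} with a conical $\cD$-metric. By Theorem~\ref{regular}, we may replace $X$ by it. Each $r_i$ now acts on a single factor.

If $\beta_i \ne \frac12$, this factor is a ball. Indeed, let $v$ be a unit eigenvector for $\zeta$, and let $\C^*$ act by scaling $v$ and fixing $v^\perp$. Its weights on $(V^*)^{\otimes 2} \otimes V^{\otimes 2}$ lie between $-2$ and $2$. Since $r_i$ fixes $\sigma_0$ and $\zeta^2 \ne 1$, all of $\C^*$ fixes $\sigma_0$. So $v \otimes v^* \in \frg^0$. Decomposing $\frg^0$ into eigenspaces for this element, we see that $\frg^0 \cdot v$ is a $\frg^0$-invariant subspace. It is therefore the whole tangent space of the factor. So $K_0$ is transitive on its unit sphere, and the factor has rank one.

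If $\Delta = 0$ or if $\cD$ is irreducible, the theorem now follows from Lemma~\ref{standard} and Selberg's lemma. Otherwise, write $\cD = \cD_1 \times \cD_2$, where $\cD_1$ is an irreducible factor on which some $r_i$ acts nontrivially. Let $\cT_1$ and $\cT_2$ be the corresponding foliations. We will show that they come from a product decomposition of a quasi-\'etale cover of $(X, \Delta)$. The factors are then pairs as in Setup~\ref{std} with conical metrics, so Theorem~\ref{regular} and induction on the number of factors of $\cD$ finish the proof.

\subsection*{Step II: product charts}

Near $x \in X$, write $z = (z^{(1)}, z^{(2)})$ and $\xi = \xi_1 + \xi_2$. As in Lemma~\ref{cones}, the germ is that of an affine cone $W = \operatorname{Spec} R$, on which $\xi_1$ and $\xi_2$ act diagonally with nonnegative weights. Let $R_1 \subset R$ be the kernel of $\xi_2$. It is algebraically closed in $R$, so $q_1 \colon W \to W_1 = \operatorname{Spec} R_1$ has irreducible general fibres. We can also view $q_1$ as the retraction given by the limit of the backward flow of $\xi_2$. This flow preserves $|z^{(1)}|$ and shrinks paths tangent to $\cT_2$. So $q_1$ preserves $|z^{(1)}|$, and it is constant along $\cT_2$ by Lemma~\ref{cones}. In particular, $\dim W_1 \le \dim \cD_1$.

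Define $q_2$ symmetrically. The fibre of $(q_1, q_2)$ over the vertex is $\{ |z| = 0 \} = \{ x \}$. So this map is finite, and it is surjective for dimension reasons. By~\eqref{normal form}, Lemma~\ref{goursat} applies. Thus $X$ is covered by \emph{product charts} $(B_1 \times B_2) / F$. The quotient map is quasi-\'etale, and the boundary and the metric pull back to products.

At any point of such a chart, the germ of $B_1 / F$ is recovered from the first integrals of $\cT_2$, and likewise for $B_2 / F$. By the uniqueness in Lemma~\ref{goursat}, whose proof also works for germs, changes of product charts are locally products of isometries. So the \emph{plaques} $\{ b \} \times B_2$ fit together to leaves of $\cT_2$ on all of $X$. The same holds for $\cT_1$.

\subsection*{Step III: the leaves of $\cT_2$ are algebraic}

Let $\Xi \subset X$ be the closed subset that is locally the image of $(B_1 \setminus B_1^*) \times B_2$. It is nonempty by the choice of $\cD_1$. For small $\eps > 0$, the continuous function
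\[ \delta = \min \{ \eps, \operatorname{dist}(\cdot, \Xi) \} \]
can be computed in product charts. It is therefore constant on the leaves of $\cT_2$.

Let $\cP \to X \setminus \Xi$ be the transverse frame bundle. In a chart, its points are pairs consisting of a germ of holomorphic isometry $(\cD_1, 0) \to B_1^*$ and a point of $B_2$, modulo the free action of $F$. The leaves of $\cT_2$ lift to $\cP$, with plaques obtained by fixing the germ. The group $G_1 = \Aut(\cD_1)$ acts locally on $\cP$ by precomposition, locally simply transitively on the plaques. An element $g$ acts at every point where $\delta > \operatorname{dist}(0, g \cdot 0)$. Hence for each leaf $L \subset \cP$, all $g$ near $1$ act on the \emph{whole} of $L$, and $Lg$ is again a leaf.

The closure of $\{ g \mid Lg = L \}$ is a closed local subgroup of $G_1$. By Cartan's closed subgroup theorem, it is a local Lie subgroup. Its Lie algebra satisfies $\mathfrak h_{Lg} = \operatorname{Ad}(g)^{-1} \mathfrak h_L$. So these algebras form a local subsystem $\mathfrak h$ of the adjoint local system $\mathbb V_1$ of $G_1$ on $X^*$.

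We check that $\mathbb V_1$ is irreducible. It underlies a polarized variation of Hodge structure, so it is semisimple, and the Hodge components of a flat endomorphism are flat~\cite[Section~1]{Del87}. Each component commutes with the Higgs field and its adjoint. These generate the simple Lie algebra $\frg_1$, so the component is a scalar.

If $\mathfrak h = \mathbb V_1$, all leaves are locally dense and $\delta$ is locally constant on $X \setminus \Xi$. This is impossible, since $\delta$ is positive there and tends to zero at $\Xi$. So $\mathfrak h = 0$. Then every leaf $L$ meets each sufficiently small product chart of $\cP$ in at most one plaque, and so it is closed. It lies in a level set of $\delta$, which is compact. Its image in $X$ is therefore a projective subvariety.

\subsection*{Step IV: the product decomposition}

Let $W_1$ be the normalization of the closure, in the Chow variety, of the family of general leaves of $\cT_2$. The support of any member is connected and is a union of plaques, so it is a single leaf. Leaves are irreducible, and the multiplicity is determined by the degree. The universal family thus maps finitely and birationally to $X$. By Zariski's main theorem, we obtain a morphism $q_1 \colon X \to W_1$ whose fibres are the leaves.

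A general fibre $(L, \Delta|_L)$ is a klt pair with ample log canonical divisor, so its automorphism group is finite. Near $L$, the product charts glue to a trivialization of the family of pairs along $\cT_1$. The family is therefore generically isotrivial, and it becomes algebraically trivial after a generically finite base change. The two trivializations agree up to an automorphism, because the automorphism group is finite. So the general leaves of $\cT_1$ are algebraic as well. As before, they define a morphism $q_2 \colon X \to W_2$.

The product charts show that $(q_1, q_2)$ is finite. Lemma~\ref{goursat} gives a quasi-\'etale cover $\hat W_1 \times \hat W_2 \to X$. By Step~I, each component of $\Delta$ is invariant under $\cT_1$ or $\cT_2$. So the boundary pulls back to a product, and so does the metric. This completes the proof of Theorem~\ref{split}. \qed

\subsection*{Proof of Corollaries~\ref{cor ball}, \ref{cor disc} and~\ref{cor rank}}

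For the ball we have $K = \mathrm{GL}(n, \C)$, so the frame bundle is a uniformizing system on every pair. The bundle $P \times_K \frg$ consists of the trace-free endomorphisms of $\cT \oplus \sO$, and its second Chern class is $2(n+1) \, \cc_2 - n \, \cc_1^2$. Corollary~\ref{cor ball} follows from Theorem~\ref{main} and Lemma~\ref{cones}.

A splitting into parabolic line bundles is a uniformizing system for the polydisc, and here $\mathfrak b = 0$. Corollary~\ref{cor disc} follows from Theorems~\ref{main} and~\ref{split}.

In Corollary~\ref{cor rank} we also have $\mathfrak b = 0$, so the pair is a cone manifold. Step~I above shows that all $\beta_i$ equal $\frac12$, and Lemma~\ref{standard} applies. \qed

\end{document}
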